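\documentclass[12pt,a4paper,twoside,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumitem}

\newcommand{\MM}{\mathcal{M}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\title[The time of hyperbolization]{A uniform bound on the time of hyperbolization for 3 dimensional Ricci flow}
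\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the time which Ricci flow with surgery needs to find the hyperbolic metric of a closed hyperbolic $3$-manifold $M$.
Suppose that the initial metric has scalar curvature at least $-6$ and that its areas are at most $L$ times the hyperbolic ones.
We prove that the component diffeomorphic to $M$ has no surgeries after time $CL^4$, and that from then on the rescaled metric is within $CLt^{-1/4}$ of a hyperbolic metric.
The constant $C$ depends only on $M$.
No bound on the volume, the diameter or the injectivity radius of the initial metric is needed, and no further bound on its curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about the time at which a Ricci flow with surgery enters its final, non-singular regime.
In short, we prove the following.

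\begin{quote}
\textit{Let $M$ be a closed hyperbolic $3$-manifold and $g_0$ a metric with $\scal \geq -6$ whose areas are at most $L$ times the hyperbolic ones.
After time $C L^4$, the non-spherical part of the Ricci flow with surgery starting from $g_0$ is smooth and almost hyperbolic.
Here $C$ depends only on $M$.}
\end{quote}

Perelman \cite{Per2} showed that on a hyperbolic manifold the Ricci flow with surgery eventually converges to the hyperbolic metric after rescaling.
Bamler proved that there are only finitely many surgeries and that $|{\Rm}| < Ct^{-1}$ for large $t$, first for manifolds whose aspherical pieces are hyperbolic \cite{Bam1} and then in general \cite{Bam2}.
Lott \cite{Lott} has recently determined the limits on flat, Nil and Sol manifolds.
These theorems concern one flow at a time, and they do not say when the asymptotic regime begins.
The reason is that they rest on the monotonicity of the normalized volume.
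This quantity is almost constant whenever the flow is close to the complete hyperbolic metric on \emph{some} link complement in $M$.
There are infinitely many such link complements, and monotonicity alone does not limit the time spent near them.

Quantitative results are known in two other situations.
If a hyperbolic metric is already approximately present, one can use the stability theorem of Ye \cite{Ye}, or the elliptic methods of Hamenst\"adt and J\"ackel \cite{HJ}; see also \cite{JVP} for the cusped case.
And if the manifold is a homotopy sphere, the extinction time is bounded in terms of an initial area and a lower bound for the initial scalar curvature \cite{Per3, CM}.
Our theorem is a counterpart of this last bound for hyperbolic manifolds.

The area that we use is the asymptotic least area $\Ar(g)$ of a sequence of almost totally geodesic, equidistributed surfaces, normalized to be $1$ for the hyperbolic metric $\ov g$ (Definition \ref{Def:A}).
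If $g \leq L \ov g$, or more generally if some map $(M, \ov g) \to (M,g)$ homotopic to the identity expands areas by a factor of at most $L$, then $\Ar(g) \leq L$.
We call a Ricci flow with surgery \emph{admissible} if $\scal \geq -6$ initially and the cutoff is sufficiently precise (see section \ref{sec:prelim}).
Each of its time slices consists of one \emph{principal component} diffeomorphic to $M$ and possibly some $3$-spheres.

\begin{Theorem} \label{Thm:main}
Let $(M, \ov g)$ be a closed, connected, orientable hyperbolic $3$-manifold.
There are constants $C, C_0, C_1, \ldots < \infty$ with the following property.

Let $g_0$ be any metric on $M$ with $\scal \geq -6$, let $L = \Ar(g_0)$, and let $\MM$ be any admissible Ricci flow with surgery starting from $g_0$.
Then there are no surgeries on the principal component at times $t \geq C L^4$.
Moreover, this component carries a hyperbolic metric $g_\infty$ such that
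\[ \Big\Vert \frac{1}{4t}\, g(t) - g_\infty \Big\Vert_{C^m(g_\infty)} \leq C_m\, L\, t^{-1/4} \qquad \text{for all } t \geq C L^4, \; m \geq 0. \]
\end{Theorem}

In particular, the time $T$ and the constant in the bound $|{\Rm}| < Ct^{-1}$ of \cite{Bam1} are uniform on the principal component, over a class of initial metrics which is subject to two one-sided bounds only.
By scaling, if $g_0 \leq L \ov g$ and $\scal \geq -6\sigma$ with $\sigma > 0$, then the surgeries on the principal component stop by time $C \sigma^3 L^4$.

We point out what the theorem does not do.
It does not cover manifolds with a non-trivial torus decomposition, and it makes no claim about the lifetime of the spherical components.
The constant $C$ comes from a compactness argument and is not explicit.
We do not know whether the exponent $4$ is optimal; the metrics $L \ov g$ show that a time of order $L$ is needed to become almost hyperbolic.

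The proof goes as follows.
Hamilton's formula for the area of minimal surfaces \cite{Ham} shows that $\Ar - 1$ decays at least like $t^{-1/4}$ in the normalized flow, no matter which link complements the flow passes.
Lowe and Neves \cite{LN} used this observation, together with Perelman's convergence theorem, to prove that $\Ar \geq 1$ whenever $\scal \geq -6$.
It follows that after time $CL^4$ the least area surfaces are on average almost totally geodesic, and that the scalar curvature along them is almost $-6$.
The new step is to conclude from this that the \emph{whole} principal component is almost hyperbolic.
Since the volume is not controlled, the surfaces could a priori spread thinly over a huge thick part, or accumulate in a region which has nothing to do with the topology of $M$.
We exclude the first possibility by a degree argument, which combines Gromov's nerve and smoothing techniques \cite{Gro} (compare also \cite{BBBMP}) with a pseudo-metric that counts separating surfaces.
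This produces a non-collapsed hyperbolic limit which carries an invariant measure.
As in \cite{CMN, LN}, Ratner's theorem describes this measure.
We then use the embeddedness of least area planes and the Gau\ss-Bonnet theorem to show that the limit is compact.

Section \ref{sec:prelim} collects the facts on Ricci flows with surgery that we need.
Section \ref{sec:area} treats the evolution of areas, and section \ref{sec:leaves} the combinatorics of the lifted surfaces.
The degree argument is carried out in section \ref{sec:thick}, and the limit is analyzed in section \ref{sec:limit}.
Section \ref{sec:proof} finishes the proof.

\section{Ricci flows with surgery and their long-time estimates} \label{sec:prelim}
We use the definitions of \cite[sections 2, 3]{Bam1}.
Fix a surgery model with positive scalar curvature, and a function $\delta(t)$ that is small enough for the results quoted below.
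A Ricci flow with surgery on $[0,\infty)$ with initial slice $(M,g_0)$ is \emph{admissible} if $\scal_{g_0} \geq -6$ and if, after parabolic rescaling by some factor $\geq 1$, it has normalized initial conditions and $\delta(t)$-precise cutoff.
Every metric with $\scal \geq -6$ is the initial metric of such a flow.
Surgeries are performed along central spheres of $\delta$-necks, and on the inserted caps we have $\scal > 0$ and $|{\Ric}| \leq 2 \scal$.

Since $M$ is irreducible, the principal component is obtained at each surgery time by replacing finitely many balls.
So we can identify it with $M$, in a way that is canonical up to homotopy.
We write $\Gamma = \pi_1(M)$.
Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $M$ and the surgery model.

We will work with the normalized metrics on the principal component,
\[ g_\tau = \frac{g(t)}{1+4t}, \qquad \tau = \tfrac14 \log (1+4t), \]
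and set $E = \Ric + 2 g_\tau$ and $S = \tr E = \scal + 6$.
With $\Box = \nabla_\tau - \triangle$ we have
\begin{equation} \label{eq:flow}
 \partial_\tau g_\tau = -2E, \qquad \Box E = 2E - 2 S g_\tau + O(|E|^2), \qquad \Box S = 2|E|^2 - 4S .
\end{equation}
Here we use that $E$ determines the curvature tensor in dimension $3$.
The maximum principle gives $S \geq 0$, also across surgery times.

\begin{Lemma} \label{Lem:EbyS}
For all $\tau \geq 1$ and $\Lambda \geq C$ we have $|E| \leq \Lambda S + C \Lambda^{-1}$.
\end{Lemma}
\begin{proof}
By (\ref{eq:flow}), $\Box |E| \leq b (|E| + |E|^2)$ for a universal $b \geq 2$, wherever $E \neq 0$.
Let $\Lambda \geq b$ and $y = |E| - \Lambda S$.
Where $y \geq (2b+8)\Lambda^{-1}$ we have $\Lambda S \leq |E|$ and $y \leq |E|$, and hence
\[ \Box y \leq (b+4) |E| - \Lambda |E|^2 \leq - \tfrac12 \Lambda y^2 . \]
On the inserted caps $|E| \leq 2S$, so $y \leq 0$ there.
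The maximum principle yields $y \leq (2b + 8 + 2\tau^{-1}) \Lambda^{-1}$.
\end{proof}

For $x \in (M, g_\tau)$ let
\[ \rho(x) = \sup \{ r \leq 1 \; : \; \sec \geq - r^{-2} \text{ on } B(x,r) \}. \]
This function is $1$-Lipschitz.
We say that $x$ is \emph{$w$-thick} if $\vol B(x,\rho(x)) \geq w \rho^3(x)$.
We say that $x$ is \emph{$r$-regular} if the injectivity radius at $x$ is at least $r$, the parabolic neighborhood $B(x,r) \times [\tau - r^2, \tau]$ is unaffected by surgeries, and $|{\Rm}| \leq r^{-2}$ on it.
In the following result of Perelman, it is important that the constants do not depend on the flow.

\begin{Proposition} \label{Prop:Perelman}
The following holds for all admissible flows.
\begin{enumerate}[label=(\alph*)]
\item For every $w > 0$ there are $r > 0$ and $T < \infty$ such that for $\tau \geq T$ every $w$-thick point is $r$-regular.
\item For all $r > 0$ and $D_0 < \infty$ there are $r' > 0$ and $T < \infty$ such that: if $\tau \geq T$, $x$ is $r$-regular, $D \leq D_0$ and $S \leq 1$ on $B(x,D)$, then every point of $B(x,D)$ is $r'$-regular.
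\end{enumerate}
\end{Proposition}

Part (a) is \cite[6.8, 7.3]{Per2}; see also \cite[Proposition 4.1]{Bam1} and \cite[Part A, section 3]{Bam2}.
Part (b) combines the noncollapsing and canonical neighborhood statements at bounded distance \cite[6.3(a),(b)]{Per2} with the gradient estimates in canonical neighborhoods and the Hamilton--Ivey estimate.
This is how they are used in the proof of \cite[7.2(b)]{Per2}; see \cite[sections 84, 88]{KL}.

\begin{Lemma} \label{Lem:limit}
Consider normalized time slices $(M, g_k)$ of admissible flows, at times $\tau_k \to \infty$.
Let $x_k$ be $r$-regular and suppose that $\inf_{B(x_k, r/2)} S \to 0$.
Then a subsequence of $(M, g_k, x_k)$ converges smoothly to a complete hyperbolic manifold.
\end{Lemma}
\begin{proof}
Take a limit of the parabolic neighborhoods and apply the strong maximum principle to the last equation in (\ref{eq:flow}).
This shows that $E \to 0$ with all derivatives on $B(x_k, r/2)$.
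Now suppose that $E \to 0$ uniformly on $B(x_k, D)$, where $D \leq D_0$.
By Proposition \ref{Prop:Perelman}(b) all points of this ball are $r'$-regular, so the same argument gives $E \to 0$ on $B(x_k, D + r'/2)$.
As $r'$ depends only on $r$ and $D_0$, we reach every radius.
\end{proof}

The next lemma is a form of Ye's stability theorem \cite{Ye}.
We include the argument because we need the rate.
By ``$\varepsilon$-close'' we always mean close in the $C^{[\varepsilon^{-1}]}$-sense.

\begin{Lemma} \label{Lem:stability}
There is an $\varepsilon_0 > 0$ such that if $g_{\tau_0}$ is $\varepsilon_0$-close to a hyperbolic metric, then there are no surgeries on the principal component after time $\tau_0$, and there is a hyperbolic metric $g_\infty$ with
\[ \Vert g_\tau - g_\infty \Vert_{C^m} \leq C_m e^{-(\tau - \tau_0)} \qquad \text{for} \quad \tau \geq \tau_0 + 1 . \]
\end{Lemma}
\begin{proof}
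By Mostow rigidity, all hyperbolic metrics on $M$ are isometric to $\ov g$.
As long as $\sup |E|$ is small there are no necks, and hence no surgeries.
For traceless symmetric $2$-tensors $h$, Koiso's Bochner formula \cite{Koi} gives $\int |\nabla h|^2 \geq (3 - C \sup |E|) \int |h|^2$.
Applying it to the traceless part of $E$ and using (\ref{eq:flow}), we get
\begin{equation} \label{eq:L2}
 \frac{d}{d\tau} \int_M |E|^2 \leq - \big( 2 - C \sup |E| \big) \int_M |E|^2 .
\end{equation}
As long as $g_\tau$ is also $2$-bilipschitz to $g_{\tau_0}$, parabolic estimates bound $\Vert E(\tau+1) \Vert_{C^m}$ by $C_m \Vert E(\tau) \Vert_{L^2}$.
So $\sup |E| \leq C \varepsilon_0 e^{-(\tau - \tau_0)/2}$, and for small $\varepsilon_0$ both conditions persist for all time.
Then $\sup |E|$ is integrable in time, and (\ref{eq:L2}) improves to $\Vert E \Vert_{L^2} \leq C e^{-(\tau - \tau_0)}$.
Integrating $\partial_\tau g_\tau = -2E$ proves the lemma.
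\end{proof}

\section{Evolution of areas of minimal surfaces} \label{sec:area}
The following result is due to Kahn and Markovi\'c \cite{KM}, with the curvature estimate of Seppi \cite{Sep} and the equidistribution of Labourie \cite{Lab} and Lowe and Neves \cite{LN}.

\begin{Proposition} \label{Prop:surfaces}
There is a sequence of closed, oriented, possibly disconnected, $\pi_1$-injective minimal immersions $\Sigma_j \to (M, \ov g)$ whose second fundamental forms go to $0$ uniformly and whose tangent planes become equidistributed in the Grassmann bundle of $(M, \ov g)$.
\end{Proposition}

We fix such a sequence.
Note that $\area_{\ov g} \Sigma_j / 2\pi |\chi(\Sigma_j)| \to 1$.

\begin{Definition} \label{Def:A}
For a metric $g$ on $M$, let $a_j(g)$ be the infimum of the $g$-areas of all maps homotopic to $\Sigma_j \to M$, divided by $2\pi |\chi(\Sigma_j)|$.
Set $\Ar(g) = \limsup_{j \to \infty} a_j(g)$.
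\end{Definition}

We recall the basic properties of the minimizers from \cite{SY} and \cite[sections 1--4]{FHS}.

\begin{Proposition} \label{Prop:FHS}
For every $g$ and $j$, the infimum is attained by a stable minimal immersion $F \to M$, which we call a \emph{least area surface}.
The components of its pullback to the universal cover $\td M$, which we call \emph{leaves}, are properly embedded planes.
Every compact disk in a leaf has least area among the disks with the same boundary, and the intersection of two leaves is empty or non-compact.
\end{Proposition}

We denote by $\mu$ the area measure of $F$ divided by $2\pi |\chi(\Sigma_j)|$, and also its push-forward to $M$.
Its total mass is $a_j(g)$.
If $A$, $K$ and $n$ are the second fundamental form, the intrinsic curvature and the unit normal of $F$, then the Gau\ss\ equation reads
\begin{equation} \label{eq:Gauss}
 K + 1 = \tfrac12 S - E(n,n) - \tfrac12 |A|^2 .
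\end{equation}

\begin{Lemma} \label{Lem:area}
In an admissible flow, $a(\tau) = a_j(g_\tau)$ is locally Lipschitz between surgery times and does not jump up at surgery times.
For almost every $\tau$ and every least area surface at time $\tau$,
\[ a' = 1 - a - \tfrac12 \int \big( S + |A|^2 \big) d\mu . \]
In particular, $e^{\tau} (a(\tau) - 1)$ is non-increasing.
\end{Lemma}
\begin{proof}
The area of a fixed least area surface is an upper barrier for the infimum.
So at a time of differentiability, $a' = - \int (S - E(n,n)) d\mu$.
The formula follows from (\ref{eq:Gauss}) and $\int K d\mu = -1$.

The treatment of a surgery time $\tau_*$ follows \cite[section 91]{KL}.
The part $U$ of the principal component which stays in the principal component is the complement of finitely many balls, each bounded by the central sphere of a $\delta$-neck.
It suffices to show that $F \subset U$ shortly before $\tau_*$, because the metrics converge on the compact set $\ov U$.
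If not, then some leaf enters a lift of one of these balls.
Rescale the neck to unit size.
Since the leaf is non-compact, it contains a disk which meets the ball and is bounded by a simple closed curve on a cross-sectional sphere in $U$, at distance about $\frac12 \delta^{-1}$ from the central sphere.
By the monotonicity formula, this disk has area at least $c \delta^{-1}$.
By Proposition \ref{Prop:FHS}, its area is at most that of the cross-sectional sphere.
This is impossible for small $\delta$.
\end{proof}

The next result and its method of proof are due to Lowe and Neves \cite{LN}.
We give the proof in the form that we need.

\begin{Lemma} \label{Lem:LN}
If $\scal_g \geq -6$, then $\liminf_{j \to \infty} a_j(g) \geq 1$.
\end{Lemma}
\begin{proof}
Consider an admissible flow starting from $g$.
By Perelman's theorem \cite{Per2} (see also \cite[Introduction, Theorem 1.4(a)]{Bam2}), Lemma \ref{Lem:stability} applies at some time.
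By Mostow rigidity we may assume $g_\infty = \ov g$.
So $h = g_\tau - \ov g$ satisfies $\epsilon := \Vert h \Vert_{C^1} \leq C' e^{-\tau}$ for large $\tau$, where $C'$ depends on the flow.

Let $\Sigma$ be a component of $\Sigma_j$, with $j$ large.
The corresponding cover of $(M, \ov g)$ is identified with $\Sigma \times \IR$ by the normal exponential map.
Let $\pi$ be the projection to $\Sigma$.
Consider a $2$-plane at distance $r$ from $\Sigma$ that makes an angle $\vartheta$ with the equidistant surface, and put $\beta = \min \{ 1, r + \vartheta \}$.
Since $\Sigma$ is minimal with small principal curvatures, the Jacobian of $\pi$ on this plane is at most $1 - c\beta^2$.
On the other hand, the ratio of its area elements for $g_\tau$ and $\ov g$ is at least
$1 + \frac12 (\tr_{\Sigma} h) \circ \pi - C \epsilon \beta - C \epsilon^2$.
So on every plane
\[ d\area_{g_\tau} \geq \big( 1 + \tfrac12 (\tr_\Sigma h) \circ \pi - C \epsilon^2 \big) \, | \pi^* d\area_\Sigma | . \]
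A surface homotopic to $\Sigma$ projects onto $\Sigma$ with degree one.
By equidistribution,
\[ \liminf_{j \to \infty} a_j(g_\tau) \geq 1 + \frac{1}{3 \vol(M, \ov g)} \int_M \tr h - C \epsilon^2 . \]
Since $S \geq 0$, the volume of $g_\tau$ decreases to that of $\ov g$, which implies $\int_M \tr h \geq - C\epsilon^2$.
By Lemma \ref{Lem:area}, we obtain
$\liminf_j (a_j(g) - 1) \geq - C \epsilon^2 e^{\tau}$.
The right hand side goes to $0$ as $\tau \to \infty$.
\end{proof}

\section{Walls and leaves} \label{sec:leaves}
We call the components of the pullback of $\Sigma_j$ to $\IH^3 = (\td M, \ov g)$ \emph{walls}, and give each of them the \emph{weight} $1/2\pi |\chi(\Sigma_j)|$.
From now on $j$ is large, so that the principal curvatures of the walls are small.
We will use the following standard properties of such surfaces (see \cite{Eps}).
Walls are uniformly quasiconvex embedded planes with a limit circle at infinity.
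If a geodesic crosses a wall at an angle $\geq \pi/4$, then it moves away from the wall at a linear rate in both directions, and the projection of the wall to the geodesic has uniformly bounded length.

\begin{Lemma} \label{Lem:walls}
\begin{enumerate}[label=(\alph*)]
\item For large $j$, every geodesic segment of length $1$ is crossed at an angle $\geq \pi/4$ by walls of total weight at least $c$.
\item For all $b, \eta > 0$ there is a $D < \infty$ such that for large $j$ the following holds: if $\dist(z,z') \geq D$, then the walls that pass within distance $b$ of both $z$ and $z'$ have total weight less than $\eta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By Proposition \ref{Prop:surfaces}, the weighted walls converge on compact sets to a non-zero invariant measure on the space of totally geodesic planes.
Since $\Gamma$ is cocompact, this gives (a).
In (b), quasiconvexity implies that the walls in question stay within a distance $b'(b)$ of a segment of length $D$.
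The invariant measure of the set of totally geodesic planes with this property goes to $0$ as $D \to \infty$.
\end{proof}

Now let $F$ be a least area surface for a metric $g$.
Each wall corresponds to a leaf, to which it is properly homotopic by a homotopy with bounded tracks.
The bound depends on $g$ and $j$.
We give the leaf the weight of its wall.
By Proposition \ref{Prop:FHS}, walls with disjoint limit circles have disjoint leaves.

For $Y \subset \td M$, let $\nu(Y)$ be the total weight of the leaves that meet $Y$.
Each leaf is cooriented and hence bounds a closed positive half-space.
Let $d_F(x,y)$ be the total weight of the leaves whose positive half-space contains exactly one of $x, y$.
Then $d_F$ is a $\Gamma$-invariant pseudo-metric on $\td M$, and $d_F(x,y) \leq \nu(Y)$ for every connected set $Y$ containing $x$ and $y$.

If $x$ is $r_1$-regular, $r \leq r_1/10$ and $\td x$ is a lift of $x$, then by the monotonicity formula every leaf that meets $B(\td x, r)$ has area at least $cr^2$ in $B(\td x, 2r)$.
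Hence
\begin{equation} \label{eq:numu}
 \nu ( B(\td x, r) ) \leq C r^{-2} \mu ( B(x, 2r) ) .
\end{equation}

\begin{Lemma} \label{Lem:leaves}
The following holds for large $j$, with $c$ independent of $g$ and $j$.
\begin{enumerate}[label=(\alph*)]
\item For $x \in \td M$ and $z \in \IH^3$ there is a $C' = C'(g,j,x,z)$ such that $d_F(x, \gamma x) \geq c \dist(z, \gamma z) - C'$ for all $\gamma \in \Gamma$.
In particular, $d_F(x, \gamma x) \geq c\, \ell(\gamma)$, where $\ell(\gamma)$ is the hyperbolic translation length.
\item For every $b$ there is a $b' < \infty$, independent of $g$ and $j$, such that: if $Y \subset \td M$ is connected and $\nu(Y) \leq b$, then there is a point $z \in \IH^3$ within distance $b'$ of all walls whose leaves meet $Y$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Consider a wall that crosses the segment from $z$ to $\gamma z$ at an angle $\geq \pi/4$, far enough from its ends.
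Its leaf separates $x$ from $\gamma x$.
So the first claim follows from Lemma \ref{Lem:walls}(a).
For the second, use $d_F(x, \gamma^i x) \leq i\, d_F(x, \gamma x)$ and let $i \to \infty$.

(b) Let $P, P'$ be two such walls, at distance $d$ from each other.
Consider a wall that crosses a shortest segment between them at an angle $\geq \pi/4$, at distance at least $C$ from its ends.
Its limit circle is disjoint from those of $P$ and $P'$ and separates them.
So its leaf separates the leaves of $P$ and $P'$ and therefore meets $Y$.
By Lemma \ref{Lem:walls}(a), $c(d - C) \leq b$.

It remains to apply the Helly property of quasiconvex sets in $\IH^3$, whose proof we recall.
Fix $o \in \IH^3$.
Among our finitely many walls, let $P$ be farthest from $o$, and let $z \in P$ be a point closest to $o$.
Given another wall $P'$, choose a point $z' \in P'$ closest to $o$, and points $q \in P$, $q' \in P'$ at bounded distance from each other.
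The segment from $o$ to $q$ passes near $z$, and the segment from $o$ to $q'$ passes near $z'$.
These segments stay close to each other and $\dist(o,z') \leq \dist(o,z)$.
So $z$ is near the segment from $z'$ to $q'$, and hence near $P'$.
\end{proof}

\section{Leaves in the thick part} \label{sec:thick}
In this section we show that a definite amount of leaves passes through a single ball of controlled geometry.
This is what replaces a bound on the volume.

\begin{Proposition} \label{Prop:anchor}
There are $r, \eta > 0$ and $T < \infty$ such that the following holds for large $j$.
Let $F$ be a least area surface in a normalized time slice $(M, g_\tau)$ of an admissible flow, with $\tau \geq T$ and $a_j(g_\tau) \leq 2$.
Then there is a $100r$-regular point $x$ with $\nu(B(\td x, r)) \geq \eta$.
\end{Proposition}

\begin{proof}
We will compute $\vol(M, \ov g)$ from a cycle which is supported near the thick part.

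\emph{Step 1: The cycle.}
By the Margulis lemma of Kapovitch and Wilking \cite[Theorem 1]{KW}, there is a universal $\varepsilon_1 \leq 1/100$ such that the image of $\pi_1(B(x, \varepsilon_1 \rho(x)))$ in $\Gamma$ is virtually nilpotent for every $x$.
This image is then trivial or infinite cyclic.
Choose a maximal family of disjoint balls $B(x_a, r_a)$, where $r_a = \varepsilon_1 \rho_a / 10$ and $\rho_a = \rho(x_a)$.
The balls $B(x_a, 3r_a)$ cover $M$.
By volume comparison, the balls $B(x_a, \rho_a/4)$ have universally bounded overlap.
So there is a partition of unity $\varphi_a$ subordinate to the sets $U_a = B(x_a, 5r_a)$, such that all $|\nabla \varphi_b|$ are at most $C r_a^{-1}$ on $U_a$.

Let $\td X$ be the nerve of the cover of $\td M$ by the components of the preimages of the $U_a$.
The vertices of a simplex of $\td X$ have distinct indices $a$.
So $X = \td X/\Gamma$ is a $\Delta$-complex of bounded dimension, with one vertex $v_a$ for each $a$.
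The partition of unity defines a map $\Phi : M \to X$.
The preimage of the open star of $v_a$ lies in $U_a$, and the $3$-dimensional volume of $\Phi$ in this star, counted with multiplicity, is at most $C r_a^{-3} \vol U_a$.

Now deform $\Phi$ into the $3$-skeleton by successive radial projections, as in \cite[3.4]{Gro}.
In each simplex, the center can be chosen so that the projection increases the volume lying in that simplex by at most a bounded factor.
Points which end up in the open star of $v_a$ come from that star.
Hence $\Phi_* [M]$ is represented by an integral cycle $\sum n_\sigma \sigma$ with
\[ \sum_{\sigma \ni v_a} |n_\sigma| \leq C \rho_a^{-3} \vol B(x_a, \rho_a) \leq C . \]
As the $n_\sigma$ are integers, there is a universal $w > 0$ such that $n_\sigma \neq 0$ only if $x_a$ is $w$-thick for all vertices $v_a$ of $\sigma$.

If $x_a$ is $w$-thick, then by volume comparison all points of $B(x_a, \rho_a/4)$ are $w'$-thick for a universal $w'$.
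By Proposition \ref{Prop:Perelman}(a), we can fix $r$ and $T$ such that all these points are $100r$-regular and $\rho_a \geq 100 r$.
Let
\[ \eta_F = \sup \{ \nu(B(\td x, r)) \; : \; x \text{ is $100r$-regular} \} . \]
We have to bound $\eta_F$ from below.
If $x_a$ is $w$-thick, then a path of length at most $\rho_a/8$ starting from a lift of $x_a$ is covered by a bounded number of such balls $B(\td x, r)$.
By (\ref{eq:numu}), its endpoints $y, y'$ satisfy
\begin{equation} \label{eq:short}
 d_F(y,y') \leq C \min \big\{ \eta_F, \; \mu(B(x_a, \rho_a/4)) \big\} .
\end{equation}

The image of $\pi_1(U_a)$ is generated by loops at $x_a$ of length at most $11 r_a$.
If it is non-trivial for some $w$-thick $x_a$, then (\ref{eq:short}) and Lemma \ref{Lem:leaves}(a) bound $\eta_F$ from below in terms of the systole of $\ov g$, and we are done.
So we may assume that it is trivial for all $w$-thick $x_a$.

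\emph{Step 2: The cocycle.}
For probability measures $m_0, \ldots, m_3$ on $\IH^3 \cup \partial \IH^3$, let $V(m_0, \ldots, m_3)$ be the average signed volume of the geodesic simplex whose vertices are distributed according to the $m_i$.
This expression is bounded, multilinear, alternating and $\Gamma$-invariant, and it satisfies the cocycle identity.
Therefore
\begin{multline} \label{eq:V}
 |V(m_0, \ldots, m_3)| = |V(m_0, m_1 - m_0, m_2 - m_0, m_3 - m_0)| \\
 \leq C \prod_{i=1}^3 \Vert m_i - m_0 \Vert ,
\end{multline}
where $\Vert \cdot \Vert$ is the total variation norm.

Any equivariant assignment of probability measures to the vertices of $\td X$ defines in this way a cocycle on $X$, and its value on $\Phi_*[M]$ is $\vol(M, \ov g)$.
To see this, pull it back to a fine triangulation of $M$ by a simplicial approximation of $\Phi$.
By the prism construction, any two equivariant assignments on the vertices of the lifted triangulation give cohomologous cocycles.
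The assignment which sends each vertex to its own Dirac measure gives the hyperbolic volume.

Fix $y_0 \in \td M$ and $z_0 \in \IH^3$, and let $\kappa = 3/c$ with $c$ from Lemma \ref{Lem:leaves}(a).
By that lemma, we can define for $y \in \td M$ the probability measure
\[ m_y = \frac{\sum_{\gamma \in \Gamma} e^{-\kappa d_F(y, \gamma y_0)} \delta_{\gamma z_0}}{\sum_{\gamma \in \Gamma} e^{-\kappa d_F(y, \gamma y_0)}} . \]
The map $y \mapsto m_y$ is equivariant.
Moreover, $m_y \leq e^{2\kappa d_F(y,y')} m_{y'}$, so that
\begin{equation} \label{eq:Lip}
 \Vert m_y - m_{y'} \Vert \leq C d_F(y,y') .
\end{equation}
Consider a vertex of $\td X$, that is, a component $\td U$ of the preimage of some $U_a$.
If its stabilizer is trivial, assign to it the measure $m_y$, where $y \in \td U$ is the lift of $x_a$.
If the stabilizer is infinite cyclic, assign to it the average of the Dirac measures at the two ends of its axis.

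Only vertices of the first kind occur in simplices with $n_\sigma \neq 0$.
Combining (\ref{eq:short}), (\ref{eq:V}) and (\ref{eq:Lip}) gives
\[ \vol(M, \ov g) \leq C \eta_F^2 \sum_a \mu(B(x_a, \rho_a/4)) \leq C \eta_F^2\, \mu(M) \leq C \eta_F^2 . \qedhere \]
\end{proof}

\section{Analysis of the limit} \label{sec:limit}
We now prove that the behavior of the metric along the least area surfaces determines the whole principal component.

\begin{Proposition} \label{Prop:rigidity}
For every $\varepsilon > 0$ there are $\theta > 0$ and $T, j_0 < \infty$ such that the following holds.
Let $F$ be a least area surface in a normalized time slice $(M, g_\tau)$ of an admissible flow, with $\tau \geq T$ and $j \geq j_0$.
If
\[ a_j(g_\tau) \leq 2 \qquad \text{and} \qquad \int \big( S + |A|^2 \big) d\mu \leq \theta , \]
then $g_\tau$ is $\varepsilon$-close to a hyperbolic metric.
\end{Proposition}

\begin{proof}
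Suppose not.
Then there are counterexamples $g_k$, $F_k$, $\mu_k$, with $\tau_k, j_k \to \infty$ and $\int (S + |A|^2) d\mu_k \to 0$.
We pass to subsequences freely.
Lemma \ref{Lem:EbyS} implies $\int |E| d\mu_k \to 0$, so by (\ref{eq:Gauss})
\begin{equation} \label{eq:K}
 \int |K+1| \, d\mu_k \longrightarrow 0 .
\end{equation}

\emph{Step 1: The limit.}
Let $x_k$ be the points from Proposition \ref{Prop:anchor}.
By (\ref{eq:numu}) we have $\mu_k(B(x_k, 2r)) \geq c$, and hence $\inf_{B(x_k,2r)} S \to 0$.
By Lemma \ref{Lem:limit}, the manifolds $(M, g_k, x_k)$ converge smoothly to a complete oriented hyperbolic manifold $(N, x_\infty)$.
By our assumption, $N$ is non-compact.
We identify compact subsets of $N$ with subsets of $M$ for large $k$.

Lift $\mu_k$ to a rotation invariant measure on the oriented frames $(e_1, e_2, n)$ adapted to $F_k$.
These measures converge on compact sets to a finite, non-zero measure $\mu_\infty$ on the frame bundle $\pi_1(N) \backslash \PSL(2,\IC)$ of $N$.
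The lift of $\mu_k$ is invariant under the geodesic flow of $F_k$.
The generator of this flow differs from that of the ambient frame flow by $O(|A|)$, and $\int |A| d\mu_k \to 0$.
So $\mu_\infty$ is invariant under the frame flow and under rotations of $(e_1,e_2)$, and therefore under $\PSL(2,\IR)$.

By Ratner's theorem \cite{Rat}, every ergodic invariant probability measure is either the Haar measure or the natural measure on a complete, immersed, totally geodesic surface of finite area.
There are only countably many such surfaces.
So one of the following cases occurs.
\begin{enumerate}[label=(\Alph*)]
\item $N$ has finite volume, and $\mu_\infty$ has full support.
\item $\mu_\infty$ is a countable sum of measures carried by oriented totally geodesic surfaces of finite area.
\end{enumerate}

By Schoen's estimate for stable minimal surfaces \cite{Sch}, the second fundamental forms of the $F_k$ and their derivatives are uniformly bounded over each compact subset of $N$.
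Fix $R$, and consider the points of $F_k$ over $B(x_\infty, R)$ for which $|A|$ exceeds $R^{-1}$ somewhere within intrinsic distance $R$.
The $\mu_k$-measure of this set is at most $C(R) \int |A|^2 d\mu_k$.
So if $R_k \to \infty$ slowly enough, then after discarding sets of measure $o(1)$, all points of $F_k$ over $B(x_\infty, R_k)$ satisfy $|A| \leq R_k^{-1}$ within intrinsic distance $R_k$.
We call the remaining points \emph{good}.
If frames at good points converge to a frame of $N$, then around these points the surfaces $F_k$ converge, on larger and larger disks, to the totally geodesic plane tangent to that frame.

\emph{Step 2: Case (A) is impossible.}
In this case $N$ has a cusp.
Let $\lambda_1, \lambda_2$ be loops at $x_\infty$ that generate its fundamental group $\IZ^2$.
Their images in $\Gamma$ commute, so they have the form $\gamma_k^{p_k}$ and $\gamma_k^{q_k}$ for some $\gamma_k \neq 1$.
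The loops lie in a region of bounded geometry.
By (\ref{eq:numu}), their lifts to $\td M$ meet leaves of bounded total weight.
By Lemma \ref{Lem:leaves}(a), the integers $p_k$ and $q_k$ are bounded.
So there is a fixed parabolic element $\lambda \neq 1$ of $\pi_1(N)$ which is null-homotopic in $M$ for all $k$.

Choose a totally geodesic plane $\Pi$ in the universal cover of $N$ that meets $\lambda \Pi$ transversely.
In the upper half-space model in which $\lambda$ is a translation, any large hemisphere will do.
Let $D \subset \Pi$ be a disk which contains in its interior a point $y \in \Pi \cap \lambda \Pi$ as well as $\lambda^{-1} y$.
Since $\lambda$ is null-homotopic in $M$, the lift to $\td M$ of the immersion $D \to N$ has a transverse self-intersection.
As $\mu_\infty$ has full support, this immersion is a smooth limit of disks in $F_k$.
So for large $k$ some leaf has a transverse self-intersection, contradicting Proposition \ref{Prop:FHS}.

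\emph{Step 3: Many leaves follow one surface.}
Assume from now on that we are in case (B).
The leaves that meet $B(\td x_k, r)$ have total weight at least $\eta$, and each has area at least $cr^2$ in $B(\td x_k, 2r)$.
Choose finitely many of the surfaces in (B) such that the others have mass much smaller than $c r^2 \eta$ over $\ov{B}(x_\infty, 2r)$.
Then leaves of total weight at least $\eta/2$ contain a good point in $B(\td x_k, 2r)$ whose frame is $o(1)$-close to a frame of one of the chosen surfaces.
These surfaces are properly immersed, so they have only finitely many branches through $\ov B(x_\infty, 2r)$.

We therefore find one such surface $Y$, a point $y \in Y$, a number $\eta' > 0$ and sets $\QQ_k$ of leaves of total weight at least $\eta'$, with the following property.
Each $\mathcal L \in \QQ_k$ contains a point $y_{\mathcal L} \in B(\td x_k, 3r)$ such that the pointed leaves $(\mathcal L, y_{\mathcal L})$ converge to $(Y,y)$ on larger and larger disks, uniformly in $\mathcal L$.

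The frame bundle of $Y$ is a closed orbit, and so it is embedded in the frame bundle of $N$.
Hence over each compact part of $Y$ there is a well-defined projection $\pi$ to $Y$, on the part of $F_k$ whose oriented tangent planes are close to those of $Y$.
It is a local diffeomorphism on the disks just described, and we may assume that $\pi(y_{\mathcal L}) = y$.
For large $k$, any given path in $Y$ starting at $y$ lifts to a path in $\mathcal L$ starting at $y_{\mathcal L}$.

Distinct points of $\mathcal L$ which are obtained in this way and lie over $y$ are the centers of disjoint disks of a fixed area.
The weighted area of all leaves in $B(\td x_k, 4r)$ is at most $2$.
So there is an integer $p$ such that the leaves of $\QQ_k$ with more than $p$ such points in $B(\td x_k, 3r)$ have total weight at most $\eta'/2$.

Now choose a non-contractible simple closed curve $\alpha \subset Y$ whose total absolute geodesic curvature is at most $1/p$.
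If $Y$ is compact we take a simple closed geodesic, and otherwise a short horocycle.
Let $\lambda$ be a loop at $y$ that runs to $\alpha$, once around $\alpha$, and back.
Let $\gamma_k \in \Gamma$ be the corresponding deck transformation.
For fixed $i$ and large $k$, the lift of $\lambda^i$ to a leaf of $\QQ_k$ ends in $\gamma_k^i B(\td x_k, 3r)$.

\emph{Step 4: $\gamma_k$ is trivial for large $k$.}
By (\ref{eq:numu}) and Lemma \ref{Lem:leaves}(b), there are a constant $b'$ and points $z_k \in \IH^3$ within distance $b'$ of all walls whose leaves meet $B(\td x_k, 3r)$.
So for every fixed $i$ and large $k$, the walls of $\QQ_k$ pass within distance $b'$ of both $z_k$ and $\gamma_k^i z_k$.
If $\gamma_k \neq 1$, then the distance between these points is at least $i$ times the systole of $\ov g$.
For large $i$ this contradicts Lemma \ref{Lem:walls}(b).

\emph{Step 5: Case (B) is impossible.}
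By Step 4, the lifts of $\lambda^0, \ldots, \lambda^p$ all end in $B(\td x_k, 3r)$.
By the choice of $p$, two of these endpoints coincide in leaves of total weight at least $\eta'/2$.
Each such leaf contains a closed component of $\pi^{-1}(\alpha)$ which covers $\alpha$ at most $p$ times.
For large $k$, its total absolute geodesic curvature is less than $2$.

Since $\Gamma$ is torsion-free, this curve projects homeomorphically to a component of $\pi^{-1}(\alpha)$ in $F_k$, which is contractible in $F_k$.
We obtain a family of pairwise disjoint, contractible, simple closed curves in $F_k$.
The disks that they bound are nested or disjoint.
For each such disk $D$, the Gau\ss-Bonnet theorem gives
\[ \int_D (K+1) \geq \area D + 2\pi - 2 > \area D . \]
Let $W_k$ be the union of the disks.
Summing over the maximal ones and using (\ref{eq:K}), we find $\mu_k(W_k) \to 0$.

On the other hand, each disk contains a one-sided collar of its boundary whose area is bounded from below independently of $k$.
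These collars occur in leaves of total weight at least $\eta'/2$, and they lie in a ball of fixed radius around $\td x_k$.
On this ball the covering $\td M \to M$ has bounded multiplicity, because the geometry of $(M, g_k)$ is bounded there.
So $\mu_k(W_k)$ is bounded from below by a positive constant.
This contradiction finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{Thm:main}} \label{sec:proof}
Apply Proposition \ref{Prop:rigidity} with the constant $\varepsilon_0$ of Lemma \ref{Lem:stability}, and let $\theta \leq 1$, $T$ and $j_0$ be the resulting constants.
By Lemma \ref{Lem:LN} we have $L \geq 1$.
Set
\[ \tau_1 = T + \log (8L/\theta) . \]
Lemma \ref{Lem:area} shows that for large $j$
\[ a_j(g_\tau) - 1 \leq L e^{-\tau_1} \leq \theta/8 \qquad \text{for all} \quad \tau \geq \tau_1 . \]
Lemma \ref{Lem:LN}, applied to the metric $g_{\tau_1+1}$, gives $a_j(g_{\tau_1+1}) - 1 \geq - \theta/8$ for large $j$.
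Fix such a $j \geq j_0$.
Then $e^{\tau - \tau_1}(a_j(g_\tau) - 1)$ decreases by at most $(1+e)\theta/8 < \theta/2$ on the interval $[\tau_1, \tau_1+1]$.
By Lemma \ref{Lem:area} again, there is a time $\tau_0$ in this interval at which a least area surface satisfies
\[ \int \big( S + |A|^2 \big) d\mu \leq \theta . \]
By Proposition \ref{Prop:rigidity}, the metric $g_{\tau_0}$ is $\varepsilon_0$-close to a hyperbolic metric.

By Lemma \ref{Lem:stability}, there are no surgeries on the principal component after time $\tau_0$.
Since $e^{\tau_0} \leq CL$, we also get
\[ \Vert g_\tau - g_\infty \Vert_{C^m} \leq C_m L e^{-\tau} \qquad \text{for} \quad \tau \geq \tau_0 + 1 . \]
Finally, $e^{4\tau} = 1 + 4t$.
So $\tau \geq \tau_0 + 1$ holds as soon as $t \geq C L^4$, and $e^{-\tau} \leq t^{-1/4}$.
Replacing the factor $(1+4t)^{-1}$ by $(4t)^{-1}$ produces an error of order $t^{-1}$.
This proves the theorem. \qed

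\end{document}
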